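\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\link}{\rightharpoonup}

\title{Atomicity and Wilf-Equivalence Are Undecidable for Permutation Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two decision problems for permutation classes given by finitely many forbidden patterns. Our main result is that no algorithm decides whether such a class is atomic, which answers a question asked by Ru\v{s}kuc in 2005. We also show that no algorithm decides whether two such classes have the same enumeration, which answers a question of Garrabrant and Pak. Both problems remain undecidable for the classes obtained from one fixed finitely based class by forbidding a single further pattern. The proofs simulate a computation by propagating lines through a grid.
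\end{abstract}

\section{Introduction}

By a theorem of Fra\"\i ss\'e, a permutation class consists of the finite patterns of one possibly infinite permutation precisely when any two of its members are contained in a third (see~\cite{amr}). Such classes are called \emph{atomic}, or are said to have the \emph{joint embedding property}. Ru\v{s}kuc~\cite{ruskuc} asked whether atomicity can be decided from a finite list of forbidden patterns. Our main result, proved in Section~\ref{sec-atomic}, is that it cannot. Indeed, there is a fixed finitely based class $\U$ for which it is undecidable, given a permutation $\beta$, whether the members of $\U$ which avoid $\beta$ form an atomic class. In Section~\ref{sec-enum} we prove that it is also undecidable, given $\beta$ and $\gamma$, whether they are avoided by equally many members of $\U$ of every length.

The definitions we need are standard. The permutation $\pi$ \emph{contains} $\sigma$ if some subsequence of $\pi$ has the same relative order as $\sigma$, and otherwise it \emph{avoids} $\sigma$. A \emph{class} is a set of permutations closed under taking contained permutations, and we include the empty permutation in every class. The class of permutations avoiding every member of $B$ is written $\Av(B)$, and a class is \emph{finitely based} if it has this form with $B$ finite. Two classes are \emph{Wilf-equivalent} if they have equally many members of each length.

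Our language of slicing and propagation comes from the work of Atminas, Brignall, Korpelainen, Lozin and Vatter~\cite{abklv} on permutation graphs omitting a path and a clique. They cover a permutation by rectangles and then \emph{propagate} gridlines: a line which slices a rectangle gives rise to a perpendicular line through that rectangle, which may slice others in turn. In their setting the rectangles form no cycles, so the process ends quickly and imposes a strong structure. We propagate lines in a grid which does have cycles, and use the process to run a machine. When the machine halts, the record of its computation leaves no room for a certain vertical line, and that line is what a joint embedding needs. To pass from grids back to ordinary permutations we use two standard tools which also appear in~\cite{abklv}, independent rectangles and simple permutations.

Section~\ref{sec-earlier} reviews earlier work. Section~\ref{sec-tools} reduces both problems to problems about gridded permutations, and Section~\ref{sec-circuits} constructs the gridded class from which $\U$ is obtained. The two theorems follow in Sections~\ref{sec-atomic} and~\ref{sec-enum}, and we close with some questions which remain open.

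\section{Related Decision Problems}\label{sec-earlier}

On the decidable side, Waton~\cite{waton} characterised the atomic monotone grid classes (see also~\cite{vatter}). McDevitt and Ru\v{s}kuc~\cite{mr} showed that atomicity is decidable for consecutive patterns, and Carter~\cite{carter} showed that it is decidable for finitely defined classes of cographs.

On the undecidable side, Braunfeld treated hereditary classes of graphs~\cite{braunfeld-graphs} and then classes of structures with three linear orders~\cite{braunfeld-3d}. A permutation is a structure with two linear orders, and he left this case open. His second result is, to our knowledge, the closest to our main theorem. We take from his work the principle that the relative position of two jointly embedded structures can be made to encode a witness. He encodes a tiling in this way, while our witness is the position of one line.

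For enumeration, Garrabrant and Pak~\cite{gp} proved that it is undecidable whether the counting sequences of two finitely based classes agree modulo $2$, and raised the corresponding problem for equality. They use simple permutations as labels, and compare two classes by cancelling everything except the records of complete computations. Section~\ref{sec-enum} follows this plan, with a cancellation that is exact.

Two of our devices also have precedents. Rigid anchors are used to control embeddings in hardness proofs for pattern matching, as in Jel\'\i nek and Kyn\v{c}l~\cite{jk}. Chains of inversions passing from cell to cell underlie the antichains of Brignall~\cite{brignall}.

\section{Structural Tools}\label{sec-tools}

We identify a permutation with its plot. A \emph{gridded permutation} is a permutation whose plot has been divided into $s$ columns and $t$ rows, some of which may be empty. It is specified by giving the cell of each entry, the horizontal order within each column, and the vertical order within each row. Containment of gridded permutations is required to preserve cells. With this order, we define \emph{gridded classes}, the notation $\Av$, finite bases and atomicity just as before.

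The \emph{hull} of a set of points is the smallest closed axis-parallel rectangle containing it, and a line \emph{slices} the set if it meets this hull. We write $\sigma\oplus\tau$ for the permutation consisting of $\sigma$ with $\tau$ above and to its right, and $\sigma\ominus\tau$ when $\tau$ is instead below and to its right. An \emph{interval} is a set of entries contiguous in both position and value. To \emph{inflate} an entry by $\theta$ is to replace it by an interval isomorphic to $\theta$. A permutation is \emph{simple} if it has no intervals other than the trivial ones. Every permutation is contained in a simple permutation~\cite{brv}.

Our first task is to make gridlines visible to ordinary patterns. Fix $s$ and $t$, set $N=s+t+1$, and let $f_1,\dots,f_N$ be a decreasing sequence of points, listed from left to right. The horizontal lines through $f_1,\dots,f_{t+1}$ bound $t$ rows, and the vertical lines through $f_{t+1},\dots,f_N$ bound $s$ columns. Given a gridded permutation $X$, plot it in the resulting cells, and let $X^\circ$ be the permutation formed by $X$ together with $f_1,\dots,f_N$.

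Now fix a simple permutation $\theta$ which contains the sum of $2N+1$ copies of $2413$. Let $X^*$ be obtained from $X^\circ$ by inflating each $f_i$ by $\theta$. These $N$ intervals form the \emph{frame} of $X^*$, which is a copy of
\[
\Phi=\underbrace{\theta\ominus\cdots\ominus\theta}_{N}.
\]
The cell of any other entry can be read from its position relative to the frame. As $\Phi$ is not a sum of two nonempty permutations, $\Av(\Phi)$ is closed under $\oplus$.

\begin{proposition}\label{prop-unique}
If every cell of $X$ avoids $2413$ and $\alpha$ avoids $\Phi$, then the frame is the only copy of $\Phi$ in $\alpha\oplus X^*$.
\end{proposition}

\begin{proof}
We first claim that $X^\circ$ avoids $\theta$. Otherwise $X^\circ$ contains $2N+1$ copies of $2413$ whose hulls have pairwise disjoint projections onto both axes. Each of the $2N$ horizontal and vertical lines through $f_1,\dots,f_N$ slices at most one of these copies. Some copy is therefore unsliced, so it lies within one cell of $X$, a contradiction.

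Consider a copy of $\theta$ in $X^*$. Since $\theta$ is simple, this copy either equals one of the $N$ intervals of the frame or meets each of them in at most one entry. The second alternative would give a copy of $\theta$ in $X^\circ$. Hence $X^*$ contains exactly $N$ copies of $\theta$, and so exactly one copy of $\Phi$. Finally, any copy of $\Phi$ in $\alpha\oplus X^*$ lies within one summand, which must be $X^*$.
\end{proof}

For a gridded class $\G$, define
\[
\G^*=\Av(\Phi)\;\cup\;\{\alpha\oplus X^* : \alpha\in\Av(\Phi),\ X\in\G\}.
\]
The summand $\alpha$ serves to absorb all the permutations whose frames are incomplete.

\begin{proposition}\label{prop-transfer}
Let $\G$ be a gridded class in whose members every cell avoids $2413$. Then $\G^*$ is a permutation class, and the following hold.
\begin{enumerate}
\item[(1)] If $\G$ is finitely based, then so is $\G^*$.
\item[(2)] For every nonempty gridded permutation $Y$, we have $\G^*\cap\Av(Y^*)=(\G\cap\Av(Y))^*$.
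\item[(3)] The class $\G^*$ is atomic if and only if $\G$ is.
\item[(4)] If $A(z)$ and $G(z)$ count $\Av(\Phi)$ and $\G$ by length, then $\G^*$ is counted by $A(z)\bigl(1+z^{|\Phi|}G(z)\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Deleting an entry of $\alpha$ or of $X$ from $\alpha\oplus X^*$ leaves a permutation of the same form. Deleting an entry of the frame leaves a member of $\Av(\Phi)$, by Proposition~\ref{prop-unique}. Thus $\G^*$ is a class. The same proposition shows that $\alpha\oplus X^*$ determines $\alpha$ and $X$, which proves (4).

For (1), take $\pi\notin\G^*$ and choose a copy of $\Phi$ in $\pi$. Treating this copy as a frame, at least one of the following occurs:
\begin{itemize}
\item some other entry lies neither in a cell nor below and to the left of the whole frame;
\item the entries below and to the left of the frame contain $\Phi$;
\item the entries in the cells contain one of the finitely many gridded permutations forbidden in $\G$.
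\end{itemize}
Keep the chosen copy and a bounded number of entries witnessing the failure. The result is not in $\G^*$, because in a member of $\G^*$ the chosen copy would have to be the frame. So the minimal permutations outside $\G^*$ have bounded length.

An embedding of $Y^*$ in $\alpha\oplus X^*$, where $X\in\G$, must send frame to frame, and therefore embeds $Y$ in $X$ preserving cells. Conversely, if $X$ contains $Y$ then $X^*$ contains $Y^*$. This proves (2). It also shows that if a member of $\G^*$ contains both $X_1^*$ and $X_2^*$, then a member of $\G$ contains both $X_1$ and $X_2$, which is one direction of (3).

For the other direction, every member of $\G^*$ is contained in one of the form $\alpha\oplus X^*$. If $X\in\G$ contains $X_1$ and $X_2$, then $\alpha_1\oplus\alpha_2\oplus X^*$ lies in $\G^*$ and contains both $\alpha_1\oplus X_1^*$ and $\alpha_2\oplus X_2^*$.
\end{proof}

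Our last tool is a form of the halting problem. A \emph{normal system} consists of a finite alphabet $\Sigma$ and finitely many \emph{rules} $(u,v)$, where $u$ and $v$ are nonempty words. A \emph{move} replaces a word $uy$ by $yv$, for some rule $(u,v)$. We distinguish a letter $h$, and say that a nonempty word $w$ \emph{halts} if some sequence of moves leads from $w$ to a word beginning with $h$.

\begin{theorem}[essentially Post~\cite{post}]\label{thm-post}
There is a normal system, in which no rule $(u,v)$ has $u$ beginning with $h$, for which it is undecidable whether a given nonempty word halts.
\end{theorem}

To obtain this form of the result, take a universal Turing machine with halting state $h$. Write each configuration as a cyclic word, with the state in front of the scanned symbol and a marker between the two ends of the tape. The rules $(a,a)$ for $a\neq h$ rotate the word. Each transition replaces one short factor by another, and this is done by a rule once that factor has been rotated to the front. We fix such a system for the rest of the paper.

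\section{Propagating Lines Through a Grid}\label{sec-circuits}

Our grid has a row and a column for each of the labels $T$, $D$, $K_0$, $K_1$ and $E_a$ ($a\in\Sigma$). It also has one further row $C$ and three further columns $P$, $L$ and $R$. Figure~\ref{fig-grid} divides its cells into \emph{node cells}, \emph{link cells} and unused cells. Entries of node cells are called \emph{nodes}. Each column has exactly one node cell, which we name after that column. The nodes of $T$ are the \emph{tape nodes}, and those of $P$, $L$ and $R$ are the \emph{clock nodes}.

\begin{figure}[ht]
\[
\begin{array}{c|cccccccc}
C   &\circ  &       &\circ  &\circ  &\circ  &\bullet&\bullet&\bullet\\
K_1 &       &       &       &       &\bullet&&&\\
K_0 &       &       &       &\bullet&&&&\\
D   &       &       &\bullet&&&&&\\
E_a &\circ  &\bullet&&&&&&\\
T   &\bullet&\circ  &\circ  &&&&&\\ \hline
    &T&E_a&D&K_0&K_1&P&L&R
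\end{array}
\]
\caption{Node cells ($\bullet$) and link cells ($\circ$). The row and column $E_a$ are repeated for every letter $a$, and the cells $(E_a,E_b)$ with $a\ne b$ are unused.}\label{fig-grid}
\end{figure}

Let $x$ and $y$ be nodes such that the column of $x$ and the row of $y$ meet in a link cell. We write $x\link y$, and call this a \emph{link}, if some inversion (that is, copy of $21$) in that cell is sliced both by the vertical line through $x$ and by the horizontal line through $y$. Thus a link is one step in the propagation of a line. From links we define the following relations, in which $x,y$ are tape nodes and $p,q$ are clock nodes.
\begin{itemize}
\item There is an \emph{$a$-edge} from $x$ to $y$ if $x\link e\link y$ for some node $e$ of $E_a$. A directed path of edges spells a word in the obvious way.
\item The node $x$ is a \emph{head} of $p$ if $x\link p$. It is a \emph{tail} of $p$ if $d\link p$ and $d\link x$ for some node $d$ of $D$.
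\item The node $p$ has \emph{mark} $i$ if $k\link p$ for some node $k$ of $K_i$.
\item There is a \emph{step} $p\to q$ if, for some rule $(u,v)$, a path spelling $u$ leads from a head of $p$ to a head $x$ of $q$, a path spelling $v$ leads from a tail $y$ of $p$ to a tail of $q$, and $x$ is not above $y$.
\end{itemize}
Each instance of these relations is witnessed by a bounded number of entries, and persists when entries are added. We call a gridded permutation a \emph{circuit} if it satisfies the following conditions.
\begin{enumerate}
\item[(C1)] The cell $P$ avoids $213$, the other node cells are increasing, the link cells avoid $231$, $312$ and $321$, and the unused cells are empty.
\item[(C2)] No inversion in a link cell is sliced by the horizontal lines through two different clock nodes.
\item[(C3)] If there is an $a$-edge from $x$ to $y$, then $y$ is the next tape node above $x$, and no edge with another letter leaves $x$.
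\item[(C4)] A clock node has at most one head and at most one tail, and does not have both marks. If it is marked, then every edge leaving its head is an $h$-edge.
\item[(C5)] If $p\to q$, then $q$ is the next clock node above $p$ and lies in the same cell. If that cell is $P$, then $q$ is also the next node of $P$ to the right of $p$.
\item[(C6)] No node of $L$ is marked, and no node of $P$ lies above and to the right of a marked node of $P$.
\end{enumerate}
A failure of any condition is witnessed by a bounded number of entries, and persists when entries are added. Hence the circuits form a finitely based gridded class $\G$. By (C1) all of their cells avoid $2413$, so Proposition~\ref{prop-transfer} shows that
\[
\U=\G^*
\]
is a finitely based permutation class.

By (C5), the steps of a circuit divide its clock nodes into maximal directed paths, which we call \emph{chains}. Each chain lies in one cell and consists of vertically consecutive clock nodes. By (C4) and our assumption on the rules, no step leaves a marked node. Thus a marked node is the last node of its chain.

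We say that a clock node \emph{carries} the word $y$ if a path spelling $y$ leads from its head to its tail.

\begin{lemma}\label{lem-move}
Suppose that (C3) and (C4) hold. If $p$ carries $y$ and $p\to q$, then $q$ carries a word obtained from $y$ by one move. No node carries two different words.
\end{lemma}

\begin{proof}
By (C3), a path visits consecutive tape nodes in increasing order, and the word it spells is determined by its ends. This gives the second statement. Let $(u,v)$ be the rule witnessing the step. The path spelling $u$ starts at the head of $p$ and ends no higher than the tail of $p$, so $y=uy'$ for some word $y'$. A path spelling $y'$ then leads from the head of $q$ to the tail of $p$. It continues by a path spelling $v$ to the tail of $q$, so $q$ carries $y'v$.
\end{proof}

Next we show how to draw a computation. Let $w=w_0,w_1,\dots,w_n$ be a sequence of moves using the rules $(u_1,v_1),\dots,(u_n,v_n)$, and put $\omega=wv_1\cdots v_n$. By induction on $j$,
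\begin{equation}\label{eq-queue}
\omega=u_1\cdots u_j\,w_j\,v_{j+1}\cdots v_n .
\end{equation}
Take tape nodes $x_0,\dots,x_{|\omega|}$ and, for $1\le i\le|\omega|$, a node $e_i$ of $E_a$, where $a$ is the $i$th letter of $\omega$. Take nodes $d_0,\dots,d_n$ of $D$, and nodes $p_0,\dots,p_n$ in one chosen clock cell. Optionally, take one node $k$ of $K_0$ or $K_1$. In each cell, plot the nodes at integer points, increasing in the order of their subscripts. The links we want are
\[
x_{i-1}\link e_i\link x_i,\qquad
x_{|u_1\cdots u_j|}\link p_j,\qquad
d_j\link p_j,\qquad
d_j\link x_{|wv_1\cdots v_j|},\qquad
k\link p_n .
\]

To create them, fix once and for all distinct numbers $\varepsilon_Z\in(0,1/2)$, one for each link cell $Z$. For each desired link $x\link y$ through $Z$, let $\xi$ be the abscissa of $x$ and $\eta$ the ordinate of $y$, and add the two points
\[
(\xi-\varepsilon_Z,\ \eta+\varepsilon_Z)\quad\text{and}\quad(\xi+\varepsilon_Z,\ \eta-\varepsilon_Z).
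\]
Because the words $u_j$ and $v_j$ are nonempty, the desired links through any one cell form an order-preserving partial bijection. Consequently no two points share a coordinate, each link cell is a sum of copies of $21$, and the links present are exactly those desired. We call the result a \emph{drawing}. By \eqref{eq-queue}, its node $p_j$ carries $w_j$.

For a nonempty word $w$ and $Q\in\{P,L,R\}$, let $S_w^Q$ be the drawing with $n=0$, with no mark, and with its only clock node in $Q$. A clock node of a circuit is a \emph{$w$-start} if it plays the role of the clock node in a copy of some $S_w^Q$. Every $w$-start carries $w$. Since the numbers $\varepsilon_Z$ are fixed, $p_0$ is a $w$-start in every drawing of a sequence of moves from $w$.

\begin{proposition}\label{prop-sound}
If a chain of some circuit contains both a $w$-start and a marked node, then $w$ halts.
\end{proposition}

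\begin{proof}
The marked node is the last node of the chain. Applying Lemma~\ref{lem-move} along the chain from the $w$-start, we find that it carries a word reachable from $w$. This word is nonempty, and by (C4) its first letter is $h$.
\end{proof}

\begin{proposition}\label{prop-complete}
Suppose that $w$ halts, and let $Q\in\{P,R\}$ and $i\in\{0,1\}$. There is a circuit whose clock nodes form a single chain in $Q$, beginning with a $w$-start and ending with a node which has mark $i$.
\end{proposition}

\begin{proof}
Draw a shortest sequence of moves from $w$ to a word beginning with $h$, placing the clock nodes in $Q$ and the node $k$ in $K_i$. Conditions (C1)--(C4) and (C6) hold by construction. By \eqref{eq-queue}, and because $u_j$ is a prefix of $w_{j-1}$, we have $p_{j-1}\to p_j$ for $1\le j\le n$.

Suppose that $p_j\to p_m$. Then $m>j$, since the head of $p_m$ is above that of $p_j$. By Lemma~\ref{lem-move}, one move leads from $w_j$ to $w_m$. As the sequence is shortest, $m=j+1$. So there are no other steps, and (C5) holds.
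\end{proof}

\section{Atomicity}\label{sec-atomic}

Let $B_w$ be obtained from $S_w^P$ by adding a second node to $P$, to the left of the first and above every other entry of the row $C$. Set $\G_w=\G\cap\Av(B_w)$.

Suppose that in some circuit a node $q$ of $P$ lies above and to the left of a $w$-start $p$ of $P$. In the copy of $S_w^P$ at $p$, the other entries of the row $C$ form two inversions, both sliced by the horizontal line through $p$. By (C2), $q$ lies above both of them, so we have a copy of $B_w$. It follows that a circuit belongs to $\G_w$ if and only if
\begin{enumerate}
\item[(C7)] no node of $P$ lies above and to the left of a $w$-start of $P$.
\end{enumerate}

We shall join two circuits by placing one above the other. By (C6) and (C7), the upper circuit's part of $P$ must then fit between the $w$-starts and the marked nodes of the lower circuit. By (C5), it must do so without interrupting a step.

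\begin{lemma}\label{lem-line}
Suppose that $w$ does not halt, and let $X\in\G_w$. There is a vertical line $\lambda$ through the cell $P$ of $X$, passing through no entry, such that within $P$:
\begin{enumerate}
\item[(1)] every $w$-start lies to the left of $\lambda$, and every marked node lies to its right;
\item[(2)] no step joins nodes on opposite sides of $\lambda$; and
\item[(3)] the nodes to the left of $\lambda$ are increasing.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P$ has no $w$-start, place $\lambda$ to the left of all its nodes. Otherwise let $p$ be its rightmost $w$-start, and place $\lambda$ immediately to the right of the chain containing $p$. Chains in $P$ are horizontally consecutive, so (2) holds, as does the first half of (1).

By (C7), the nodes to the left of $p$ lie below $p$. They are therefore increasing, because $P$ avoids $213$, and unmarked, by (C6). The remaining nodes to the left of $\lambda$ are $p$ and its successors in its chain. These are increasing by (C5) and unmarked by Proposition~\ref{prop-sound}.
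\end{proof}

\begin{proposition}\label{prop-atomic}
The gridded class $\G_w$ is atomic if and only if $w$ does not halt.
\end{proposition}

\begin{proof}
Suppose first that $w$ does not halt. Take $X,Y\in\G_w$, and choose $\lambda$ for $X$ as in Lemma~\ref{lem-line}. We form a gridded permutation $Z$ from disjoint copies of $X$ and $Y$. In every row, the entries of $X$ go below those of $Y$. In every column other than $P$, the entries of $X$ go to the left of those of $Y$. In the column $P$, all entries of $Y$ are inserted at the position of $\lambda$. Then $Z$ contains $X$ and $Y$, and we must check that $Z\in\G_w$.

Each cell of $Z$ other than $P$ is the sum of the corresponding cells of $X$ and $Y$. An inversion in a link cell therefore lies within $X$ or within $Y$, and is sliced only by lines through entries of the same circuit. Hence the links of $Z$ are just those of $X$ and those of $Y$, and the same follows for edges, heads, tails, marks and steps. It holds for $w$-starts too: the nodes of $S_w^Q$ are connected by links, and each of its other entries belongs to an inversion witnessing one of those links, so a copy of $S_w^Q$ lies wholly in $X$ or wholly in $Y$.

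Conditions (C2)--(C4) are now immediate, as is (C1) for the cells other than $P$. Condition (C5) follows from part (2) of Lemma~\ref{lem-line}. Conditions (C6) and (C7) follow from part (1), since no clock node of $X$ lies above a clock node of $Y$.

It remains to exclude a copy of $213$ in $P$ which meets both $X$ and $Y$. Its greatest entry would belong to $Y$. Its first entry cannot belong to $Y$, since the nodes of $Y$ are horizontally consecutive and the whole copy would then lie in $Y$. So its first entry, and hence also its smaller second entry, belong to $X$. These two form an inversion to the left of $\lambda$, contrary to part (3) of the lemma. Thus $Z\in\G_w$.

Now suppose that $w$ halts. For $i=0,1$, let $X_i$ be the circuit given by Proposition~\ref{prop-complete} with $Q=P$ and mark $i$. Its cell $P$ is increasing, so $X_i\in\G_w$. Assume that some $Z\in\G_w$ contains both $X_0$ and $X_1$. The clock nodes of each $X_i$ lie in a chain of $Z$ whose last node has mark $i$. No node has both marks, so these two chains are distinct, and one of them lies entirely above the other.

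Let $q$ be a node of the upper chain. By (C7), $q$ lies to the right of a $w$-start in the lower chain, and by (C6) it lies to the left of the marked node of that chain. So $q$ lies horizontally between the two ends of a step, contradicting (C5). Thus $\G_w$ is not atomic.
\end{proof}

The permutation $\beta=B_w^*$ can be computed from $w$. By Proposition~\ref{prop-transfer}, the class $\U\cap\Av(\beta)$ equals $\G_w^*$, and is atomic if and only if $\G_w$ is. Proposition~\ref{prop-atomic} and Theorem~\ref{thm-post} now give our main result.

\begin{theorem}\label{thm-atomic}
For the finitely based class $\U$, it is undecidable whether $\U\cap\Av(\beta)$ is atomic for a given permutation $\beta$. Therefore it is undecidable whether $\Av(B)$ is atomic for a given finite set $B$, even when $|B|$ is bounded by a suitable constant.
\end{theorem}

\section{Enumeration}\label{sec-enum}

The cells $L$ and $R$ have played no part so far. Their purpose is to let each chain record one bit of information, which can be changed without disturbing anything else.

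\begin{proposition}\label{prop-count}
The gridded classes $\G\cap\Av(S_w^L)$ and $\G\cap\Av(S_w^R)$ have equally many members of every length if and only if $w$ does not halt.
\end{proposition}

\begin{proof}
The cells $L$ and $R$ are increasing, share a row, and are the only cells used in their columns. We may therefore move any set of nodes between them, keeping their heights, and the resulting gridded permutation is uniquely determined. This changes no links, and does not change which nodes are $w$-starts. Call two circuits \emph{equivalent} if they are related in this way. Equivalent circuits have the same length and the same chains.

The only conditions affected by moving nodes are that steps stay within a cell, and that $L$ has no marked node. So the members of an equivalence class are obtained by assigning each chain outside $P$ to either $L$ or $R$, independently, with $R$ compulsory for chains having a marked node. A circuit avoids $S_w^Q$ exactly when $Q$ contains no $w$-start. The number of permitted assignments of a chain is thus as follows.
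\[
\begin{array}{l|cc}
\text{the chain contains}&\text{avoiding }S_w^L&\text{avoiding }S_w^R\\ \hline
\text{neither a $w$-start nor a marked node}&2&2\\
\text{a $w$-start but no marked node}&1&1\\
\text{a marked node but no $w$-start}&1&1\\
\text{both}&1&0
\end{array}
\]
In each equivalence class, the number of circuits avoiding $S_w^L$, or $S_w^R$, is the product of the appropriate entries over all chains outside $P$.

If $w$ does not halt, the last line never applies, by Proposition~\ref{prop-sound}, and the two products are always equal. If $w$ halts, the first product is still at least the second in every equivalence class. It is strictly greater in the class of the circuit given by Proposition~\ref{prop-complete} with $Q=R$. So the two enumerations differ at the length of that circuit.
\end{proof}

Set $\beta=(S_w^L)^*$ and $\gamma=(S_w^R)^*$. In part (4) of Proposition~\ref{prop-transfer} the series $A(z)$ is nonzero, so the enumeration of $\G^*$ determines that of $\G$. Applying this to the two gridded classes above, and using part (2), we see that $\U\cap\Av(\beta)$ and $\U\cap\Av(\gamma)$ are Wilf-equivalent if and only if $w$ does not halt.

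\begin{theorem}\label{thm-wilf}
For the finitely based class $\U$, it is undecidable whether $\U\cap\Av(\beta)$ and $\U\cap\Av(\gamma)$ are Wilf-equivalent for given permutations $\beta$ and $\gamma$. Therefore Wilf-equivalence of finitely based permutation classes is undecidable, even for bases of bounded size.
\end{theorem}

\section{Concluding Remarks}

If two permutations have a joint embedding in a class, then they have one whose length is at most the sum of theirs. The failure of atomicity can therefore be certified by a finite search, and the same is clearly true of the failure of Wilf-equivalence. As our machine is universal, both problems are $\Pi^0_1$-complete. In particular, no computable function of $|\beta|$ bounds the length of a shortest pair witnessing that $\U\cap\Av(\beta)$ is not atomic.

Although only one pattern varies in our classes, the basis of $\U$ is very large. A class with a single forbidden pattern is closed under $\oplus$ or under $\ominus$, and so is atomic. We do not know the least basis size for which atomicity is undecidable. Nor does Theorem~\ref{thm-wilf} settle whether the Wilf-equivalence of $\Av(\beta)$ and $\Av(\gamma)$ is decidable.

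It is also natural to ask whether Theorem~\ref{thm-atomic} has an analogue for classes of permutation graphs. For antichains, the corresponding transfer is made in~\cite{abklv} by showing that the graphs involved have essentially unique permutations. Here one would need to control the permutations of every graph in the class, including those with many modules.

\end{document}
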